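\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Gm}{{\mathbb G_m}}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\tL}{\widetilde L}
\newcommand{\tM}{\widetilde M}
\newcommand{\tN}{\widetilde N}
\newcommand{\ep}{\epsilon}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\sgn}{sgn}

\title{Monoidal Jantzen Filtrations for Arbitrary Reduced Words}
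\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fujita and Hernandez conjectured that Jantzen filtrations on products of cuspidal modules for symmetric KLR algebras recover the multiplication in quantum unipotent coordinate rings.
We prove this for every reduced word in every symmetric type, and deduce their conjecture for quantum loop algebras in types B and C.
\end{abstract}
\maketitle

\section{Introduction}

Let $w$ be an element of the Weyl group of a symmetric Kac--Moody algebra. The coordinate ring of the unipotent group $N(w)$ is categorified by a monoidal category $\cC_w$ of ungraded modules over KLR algebras. A reduced word for $w$ singles out a list of simple objects, the cuspidal modules. Fujita and Hernandez \cite{FH} use R-matrices to define a monoidal Jantzen filtration on a product of cuspidal modules taken in any order. Recording the layers with a variable $t$ gives a bilinear operation $*$ on $K(\cC_w)[t^{\pm1/2}]$. They conjecture that $*$ is associative, and that the resulting algebra is the quantum coordinate ring of $N(w)$ with the simple modules as its dual canonical basis \cite[\S1.5]{FH}. They make a parallel conjecture for quantum loop algebras and their quantum Grothendieck rings \cite[Conjecture 1.3]{FH}.

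The first conjecture is known when the reduced word is adapted to a quiver \cite[Theorem 1.6]{FH}. This is a strong restriction: between two occurrences of a letter, all of its neighbours have to occur. The second is known in types ADE \cite[Theorem 1.4]{FH}. In type A, in the language of $p$-adic general linear groups, Droschl \cite{Dr} has related Jantzen filtrations on products of arbitrary irreducible representations to hyperbolic restriction.

Here we prove the first conjecture for all reduced words in all symmetric types (Theorem \ref{main}). It follows from a statement about arbitrary simple modules, which need be neither cuspidal nor real: the Jantzen filtration of their product is its grading filtration (Theorem \ref{jantzen}). We then deduce the second conjecture in types B and C (Theorem \ref{BC}), using the reduction to large rank that Fujita and Qin \cite{FQ} introduced for $(q,t)$-characters.

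The starting point is the method of McNamara \cite{Mc}, who compares algebraic and geometric induction by evaluating a natural map on Lusztig's sheaf, with purity controlling the rest. We apply it to deformed induction, and find that the two extreme orderings of a product are computed by two opposite hyperbolic restrictions. For an adapted word these are a stalk and a costalk at an attracting fixed point, where the Fundamental Example of Bernstein and Lunts \cite{BL} applies. That route to Jantzen filtrations is due to Grojnowski \cite{Gr}, Soergel \cite{So} and \cite{FH}. In general there are weights of both signs. We deal with this by taking a Fourier transform in the repelling directions only. It destroys equivariance for the full group, but it turns the two hyperbolic restrictions into a stalk and a costalk for an attracting action.

We use the hard Lefschetz theorem, so all KLR algebras are symmetric and of characteristic zero. For quantum loop algebras of types $F_4$ and $G_2$ we obtain the second conjecture only on the subcategories attached to Q-data (Corollary \ref{core}).

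\section{Definitions}

Let $Q$ be a finite quiver without loops, with vertex set $I$. Write $(\cdot,\cdot)$ for the symmetrised Euler form on $\Z I$. For $\nu\in\N I$, fix an $I$-graded vector space of dimension $\nu$. Let $E_\nu$ be the space of representations of $Q$ on it and $G_\nu$ its group of graded automorphisms.

Varieties are over $\overline{\mathbb F}_p$, sheaves have coefficients in $\kk=\overline{\mathbb Q}_l$, and Tate twists are omitted. An object of an equivariant derived category $D_G(X)$ is called perverse if its underlying complex is. It is called semisimple if it is a finite direct sum of shifts of simple perverse sheaves, and pure if it comes from a pure complex over a finite field. Pure objects are semisimple \cite{BBD,Su}.

Let $\pi\colon F_\nu\to E_\nu$ be the projection from the variety of representations equipped with a full flag of subrepresentations. Put
\[
\cL_\nu=\pi_!\kk[\dim F_\nu],\qquad R(\nu)=\End^\bullet_{G_\nu}(\cL_\nu),
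\]
where the shift is taken on each component of $F_\nu$.

\begin{theorem}\cite{VV,Ro}\label{klr}
The algebra $R(\nu)$ is the symmetric KLR algebra of $Q$, with its usual generators $e(\mathbf i)$, $x_s$, $\tau_s$. It acts faithfully on
\[
H^\bullet_{G_\nu}(F_\nu)=\bigoplus_{\mathbf i}\kk[x_1,\dots,x_{|\nu|}]\,e(\mathbf i).
\]
Here $x_s$ acts by the Chern class of the $s$-th tautological line. Up to sign, $\tau_se(\mathbf i)$ acts by a Demazure operator, or by a transposition times a power of $x_s-x_{s+1}$. Geometric induction takes $\cL_\mu\boxtimes\cL_\nu$ to a summand of $\cL_{\mu+\nu}$ and induces the usual embedding of $R(\mu)\otimes R(\nu)$ in $R(\mu+\nu)$.
\end{theorem}

The algebra $R(\nu)$ does not depend on $p$, so we may take $p$ as large as we like. It is defined over $\mathbb Q$, and its graded simple modules over $\mathbb Q$ are absolutely simple. Our results on modules therefore hold over any field of characteristic zero once they hold over $\kk$.

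Modules over $R(\nu)$ are graded, $t$ is the shift that raises degrees by one, and $\circ$ is the induction product. Let $\cP_b$, for $b\in B_\nu$, be the simple perverse sheaves occurring in $\cL_\nu$. The multiplicity spaces
\[
L(b)=\bigoplus_n\Hom(\cP_b,\pH^n\cL_\nu)
\]
are the self-dual simple $R(\nu)$-modules.

Put $\cP=\bigoplus_b\cP_b$ and $A=\End^\bullet_{G_\nu}(\cP)$. The functor
\[
M\longmapsto M^\flat=\Hom^\bullet_{G_\nu}(\cL_\nu,\cP)\otimes_{R(\nu)}M
\]
is a graded Morita equivalence from $R(\nu)$ to $A$. The algebra $A$ vanishes in negative degrees, and its degree zero part is $\prod_b\kk$. Hence $M^\flat=\bigoplus_bM_b$, and the elements of degree at least $n$ span a submodule of $M^\flat$. Let $\Gamma_nM$ be the corresponding submodule of $M$. We call $\Gamma_\bullet M$ the \emph{grading filtration}. The layer $\Gamma_nM/\Gamma_{n+1}M$ is a direct sum of modules $t^nL(b)$.

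Let $\cK$ be the sum over $\nu$ of the Grothendieck groups of finite dimensional $R(\nu)$-modules, with $t^{1/2}$ adjoined. For $M$ and $N$ of weights $\mu$ and $\nu$, set
\[
[M]\cdot[N]=t^{(\mu,\nu)/2}[M\circ N].
\]
Rescaling the weight $\nu$ part by $t^{-(\nu,\nu)/4}$ identifies this with the usual product. The dual of $M\circ N$ is $t^{(\mu,\nu)}N^*\circ M^*$. So the bar involution, which fixes each $[L(b)]$ and inverts $t^{1/2}$, is an anti-automorphism of $\cK$.

Let $z$ be a variable of degree two. For $a\in\Z$ there is a $\kk[z]$-algebra automorphism of $R(\nu)[z]$ which fixes all $e(\mathbf i)$ and $\tau_s$ and sends each $x_s$ to $x_s+az$. The \emph{deformation of $L$ with parameter $a$} is the twist of $L[z]$ by this automorphism. Products of deformed modules are always taken over $\kk[z]$. Deforming all factors with the same parameter is the same as deforming the product.

\section{Comparison of algebraic and geometric deformations}\label{sec:comparison}

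Fix self-dual simple modules $L_j=L(b_j)$ of weights $\nu_j$, for $1\le j\le r$, and a strictly monotone sequence of integers $a_1,\dots,a_r$. Let $\tL_j$ be the deformation of $L_j$ with parameter $a_j$. Put $\nu=\sum\nu_j$, $E=E_\nu$ and $G=G_\nu$.

Decompose the underlying vector space as $V_1\oplus\dots\oplus V_r$ with $\dim V_j=\nu_j$. Let $\rho\colon\Gm\to G$ act on $V_j$ with weight $a_j$. Its centraliser is $H=\prod G_{\nu_j}$. Decompose
\[
E=E^-\oplus E^0\oplus E^+
\]
by the sign of the weights of $\rho$, so that $E^0=\prod E_{\nu_j}$. We write
\[
\cL_0=\boxtimes_j\cL_{\nu_j},\qquad \cS=\boxtimes_j\cP_{b_j},\qquad R_0=\End_H^\bullet(\cL_0)=\textstyle\bigotimes_jR(\nu_j).
\]
Let $N=\boxtimes_jL_j$, and let $\tN$ be the outer product of the $\tL_j$ over $\kk[z]$.

Consider the projections and inclusions
\[
E^0\xleftarrow{\ p^\pm\ }E^0\oplus E^\pm\xrightarrow{\ i^\pm\ }E.
\]
Since the $a_j$ are monotone, the two middle spaces consist of the representations preserving the flag $V_1\subset V_1\oplus V_2\subset\cdots$ and of those preserving the opposite flag. They define the geometric induction functors $\Ind_\pm\colon D_H(E^0)\to D_G(E)$ for two opposite orders of the factors. Let $\tM_\pm$ be the product of the $\tL_j$ in the order belonging to $\Ind_\pm$. Thus
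\[
\{\tM_+,\tM_-\}=\{\tL_1\circ\dots\circ\tL_r,\ \tL_r\circ\dots\circ\tL_1\}.
\]

Define $h_\pm=p^\pm_*(i^\pm)^!\colon D_H(E)\to D_H(E^0)$. Braden's theorem \cite{Br} gives natural isomorphisms
\begin{equation}\label{braden}
h_\pm\cong p^\mp_!(i^\mp)^*.
\end{equation}
Hence $h_\pm\cP$ is pure, and so semisimple. The right hand side of \eqref{braden} is Lusztig's restriction functor up to shift. By \cite[\S9.2]{Lu}, the simple constituents of $h_\pm\cP$ therefore occur in $\cL_0$.

Through $\rho$, an object $K$ of $D_H(E^0)$ gives a complex on $E^0/\Gm=E^0\times B\Gm$. Let $\mathrm{pr}$ be the projection from this stack to $E^0$, and define
\begin{equation}\label{defT}
T(K)=\bigoplus_n\Hom(\cS,\pH^n(\mathrm{pr}_*K)).
\end{equation}
This is an additive functor, compatible with shifts, to graded modules over $H^\bullet(B\Gm)=\kk[z]$. In particular $R_0[z]$ acts on $T(\cL_0)$.

\begin{lemma}\label{generator}
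There is an isomorphism of graded $R_0[z]$-modules $T(\cL_0)\cong\tN$.
\end{lemma}

\begin{proof}
Restrict equivariance along the homomorphism $H\times\Gm\to H$, $(h,u)\mapsto h\rho(u)$. The second factor acts trivially on $E^0$ and on $\prod F_{\nu_j}$. Writing $\Pol=H^\bullet_H(\prod F_{\nu_j})$, we obtain maps
\[
\delta\colon R_0\to\End^\bullet_{H\times\Gm}(\cL_0)=R_0[z],\qquad\sigma\colon\Pol\to\Pol[z]
\]
with $\sigma(yf)=\delta(y)\sigma(f)$. The cocharacter $\rho$ has weight $a_j$ on the tautological lines of $F_{\nu_j}$. So, with the appropriate sign for the generator $z$, the map $\sigma$ is the substitution $x_s\mapsto x_s+a_jz$ on the $j$-th factor.

Let $\delta'\colon R_0\to R_0[z]$ make the same substitution and fix the other generators. By Theorem \ref{klr} we also have $\sigma(yf)=\delta'(y)\sigma(f)$. The image of $\sigma$ spans $\Pol[z]$ over $\kk[z]$, and $R_0[z]$ acts faithfully on $\Pol[z]$. Hence $\delta=\delta'$.

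Now forget the $H$-equivariance. We have $\mathrm{pr}_*\cL_0=\cL_0\otimes\kk[z]$, and the multiplicity space of $\cS$ in $\cL_0$ is $N$. So $T(\cL_0)$ is $N[z]$ with $R_0$ acting through $\delta$, which is $\tN$.
\end{proof}

The next theorem and its proof are modelled on \cite[Theorem 3.1]{Mc}.

\begin{theorem}\label{comparison}
Up to an overall grading shift, there is an isomorphism of graded $A[z]$-modules
\[
\tM_\pm^\flat\cong T(h_\pm\cP).
\]
\end{theorem}

\begin{proof}
Forgetting equivariance from a parabolic subgroup to its Levi factor is fully faithful. So $h_\pm$, applied to $G$-equivariant complexes, is right adjoint to $\Ind_\pm$ up to a fixed shift. With Theorem \ref{klr} this gives, up to that shift,
\[
\tM_\pm^\flat\cong\Hom_G^\bullet(\Ind_\pm\cL_0,\cP)\otimes_{R_0}\tN\cong\Hom_H^\bullet(\cL_0,h_\pm\cP)\otimes_{R_0}\tN.
\]
For $K\in D_H(E^0)$ there is a natural $\kk[z]$-linear map
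\[
\Hom_H^\bullet(\cL_0,K)\otimes_{R_0}T(\cL_0)\to T(K),\qquad f\otimes v\mapsto T(f)v.
\]
It is an isomorphism for $K=\cL_0$, hence for direct sums of shifts of summands of $\cL_0$. We have seen that $h_\pm\cP$ is such a sum. Naturality makes the map $A$-linear, and Lemma \ref{generator} finishes the proof.
\end{proof}

\section{The R-matrix}

We keep the notation of \S\ref{sec:comparison}. The first lemma is standard, see \cite{KKK}.

\begin{lemma}\label{unique}
Every $R(\nu)[z^{\pm1}]$-linear endomorphism of $\tM_\pm[z^{-1}]$ is multiplication by an element of $\kk[z^{\pm1}]$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $\tL_1\circ\dots\circ\tL_r$. This module has a filtration, stable under the $x_s$, with subquotients $\tau_u\otimes\tN$ indexed by the shuffles $u$. The generalised eigenvalues of the $x_s$ on such a subquotient are obtained by applying $u$ to
\[
(a_1z,\dots,a_1z,\ \dots,\ a_rz,\dots,a_rz).
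\]
As the $a_j$ are distinct, only $u=1$ leaves this sequence unchanged. An endomorphism therefore preserves the generating subspace $1\otimes\tN[z^{-1}]$. This subspace is a twist of $N[z^{\pm1}]$ by an automorphism of $R_0[z^{\pm1}]$, and $N$ is absolutely simple.
\end{proof}

The second lemma is a relative form of the Fundamental Example of \cite{BL}. Let $U$ be a representation of $\Gm$ with positive weights, all prime to $p$. Let $\iota\colon E^0\to E^0\times U$ be the zero section. Formula \eqref{defT} makes sense for any object of $D_\Gm(E^0)$.

\begin{lemma}\label{fundamental}
Let $K$ be a pure simple $\Gm$-equivariant perverse sheaf on $E^0\times U$ such that $\iota^!K$ and $\iota^*K$ are semisimple in $D_\Gm(E^0)$. Then the natural map $T(\iota^!K)\to T(\iota^*K)$ is injective. Moreover $T(\iota^!K)$ has a homogeneous $\kk[z]$-basis $\{e\}$ such that $\{z^{-\deg e}e\}$ is a basis of $T(\iota^*K)$.
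\end{lemma}

\begin{proof}
If $K$ is supported on $E^0$, the map is an isomorphism of free modules generated in degree zero. Suppose it is not. Then $\iota^*K$ lies in perverse degrees $\le-1$ and $\iota^!K$ in perverse degrees $\ge1$. By semisimplicity,
\[
H_*=\bigoplus_n\pH^n(\mathrm{pr}_*\iota^*K)\quad\text{and}\quad H_!=\bigoplus_n\pH^n(\mathrm{pr}_*\iota^!K)
\]
are finite sums of objects $\cS'\otimes\kk[z]$ with $\cS'$ simple perverse. They are generated in degrees $\le-1$ and $\ge1$ respectively.

Let $j$ be the inclusion of the complement of the zero section. The quotient of this complement by $\Gm$ is the product of $E^0$ with a weighted projective stack, and $j^*K[-1]$ descends to a pure perverse sheaf on it. Its direct image $\overline K$ on the coarse space $E^0\times\mathbb P(U)$ is again pure and perverse. Let $\varpi\colon E^0\times\mathbb P(U)\to E^0$ be the projection. Since $\Gm$ contracts $U$ to the origin,
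\[
\mathrm{pr}_*\iota^*j_*j^*K\cong\varpi_*\overline K[1].
\]
So the triangle $\iota^!K\to\iota^*K\to\iota^*j_*j^*K$ gives a long exact sequence
\[
\cdots\to H_!^n\to H_*^n\to C^n\to H_!^{n+1}\to\cdots,\qquad C^n=\pH^{n+1}(\varpi_*\overline K).
\]
The class $z$ acts on $C$ as a nonzero multiple of a relatively ample class. By the relative hard Lefschetz theorem \cite[5.4.10]{BBD},
\begin{equation}\label{HL}
z^m\colon C^{-1-m}\xrightarrow{\ \sim\ }C^{-1+m}\qquad\text{for all }m\ge0.
\end{equation}

As $C$ is killed by a power of $z$ and $H_!$ is torsion free, the connecting maps vanish. We are left with short exact sequences of semisimple perverse sheaves. They remain exact after applying $\Hom(\cS,-)$. This proves injectivity, and shows that the cokernel satisfies \eqref{HL}.

By the graded Smith normal form, $T(\iota^*K)$ has a homogeneous basis $\{v\}$ such that elements $e=z^{m(v)}v$ form a basis of $T(\iota^!K)$. We have $\deg v\le-1$ and $\deg e\ge1$, so $m(v)\ge1$. Thus each $v$ contributes a nonzero Jordan block to the cokernel, running from degree $\deg v$ to degree $\deg e-2$. By \eqref{HL} every block is centred at $-1$. Hence $\deg v=-\deg e$, that is, $m(v)=\deg e$.
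\end{proof}

Let $M$ and $M'$ be graded $R(\nu)[z]$-modules, free of finite rank over $\kk[z]$. Call a homogeneous isomorphism $f\colon M[z^{-1}]\to M'[z^{-1}]$ \emph{Lefschetz} if there is an integer $c$ with the following property. For every $b\in B_\nu$, the module $M_b$ has a homogeneous basis $\{e\}$ such that
\[
\{z^{c-\deg e}f(e)\}\ \text{ is a basis of }M'_b.
\]
Note that $c$ must be independent of $b$. The property is unaffected by shifting $M$ or $M'$, and by multiplying $f$ by a nonzero scalar or a power of $z$. It also passes to $f^{-1}$. Indeed, if $e'=z^{c-\deg e}f(e)$, then $e=z^{c+\deg f-\deg e'}f^{-1}(e')$.

\begin{theorem}\label{lefschetz}
Let $L_1,\dots,L_r$ be simple modules, deformed with strictly monotone integer parameters. There is a homogeneous isomorphism
\[
(\tL_1\circ\dots\circ\tL_r)[z^{-1}]\longrightarrow(\tL_r\circ\dots\circ\tL_1)[z^{-1}].
\]
It is unique up to a nonzero scalar and a power of $z$, and it is Lefschetz.
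\end{theorem}

\begin{proof}
We may assume that the $L_j$ are self-dual. Uniqueness follows from Lemma \ref{unique}. So it suffices to construct one Lefschetz isomorphism from $\tM_-[z^{-1}]$ to $\tM_+[z^{-1}]$. Take $p$ larger than all $|a_j-a_k|$.

Regard $E$ as a vector bundle over $E^0\oplus E^+$ with fibre $E^-$. The dual bundle is $E^0\times U$, where
\[
U=E^+\oplus(E^-)^*.
\]
All weights of $\rho$ on $U$ are positive. The pairing between the two bundles is $H$-invariant, so there is a Fourier--Deligne transform
\[
\Phi\colon D_H(E)\to D_H(E^0\times U).
\]
It preserves simple perverse sheaves and purity, and it commutes with Verdier duality up to inverting the additive character \cite[\S\S1.2--1.3]{La}.

Put $d=\dim E^-$. The Fourier kernel is trivial over the zero section, so base change gives $\iota^*\Phi\cong p^-_!(i^-)^*[d]$. Dually, $\iota^!\Phi\cong p^-_*(i^-)^![-d]$. By \eqref{braden} these isomorphisms read
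\[
\iota^*\Phi\cong h_+[d],\qquad\iota^!\Phi\cong h_-[-d].
\]
In particular each $\Phi\cP_b$ satisfies the hypotheses of Lemma \ref{fundamental}.

The algebra $A$ acts on $\Phi\cP$ by functoriality. The natural transformation $\iota^!\to\iota^*$ therefore gives a homomorphism of graded $A[z]$-modules
\[
T(\iota^!\Phi\cP)\to T(\iota^*\Phi\cP).
\]
Its component at $b$ is the map of Lemma \ref{fundamental} for $K=\Phi\cP_b$. So it becomes invertible on inverting $z$, and has bases of the required kind with $c=0$ for every $b$. By Theorem \ref{comparison}, its source and target are $\tM_-^\flat$ and $\tM_+^\flat$ up to overall shifts.
\end{proof}

A homogeneous isomorphism $M[z^{-1}]\to M'[z^{-1}]$ is \emph{normalised} if it maps $M$ into $M'$ and is nonzero modulo $z$. For two simple modules $L$ and $L'$, the normalised isomorphism $R_{L,L'}$ in Theorem \ref{lefschetz} is the R-matrix of \cite{KKK}. When $L$ or $L'$ is real, the following consequence is contained in \cite{KKKO}. For type A, compare \cite{Dr}.

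\begin{corollary}
Let $L$ and $L'$ be simple. Write $[L\circ L']=\sum_{n=n_0}^{n_1}t^ny_n$, where each $y_n$ is a sum of classes $[L(b)]$ and $y_{n_0},y_{n_1}\ne0$. Then $R_{L',L}R_{L,L'}$ is a nonzero scalar multiple of $z^{n_1-n_0}$. The image of $R_{L,L'}$ modulo $z$ is semisimple, with class $y_{n_0}$ up to shift.
\end{corollary}

\begin{proof}
The degrees of the basis vectors $e$ range from $n_0$ to $n_1$. Since $R_{L,L'}$ is normalised, $c=n_0$. So $R_{L,L'}$ is diagonal with entries $z^{\deg e-n_0}$. The normalised multiple of its inverse is $z^{n_1-n_0}R_{L,L'}^{-1}$, and its kernel modulo $z$ is $\Gamma_{n_0+1}(L\circ L')$.
\end{proof}

\section{Associativity}

Let $L_1,\dots,L_\ell$ be self-dual simple modules, deformed with integer parameters $a_1<\dots<a_\ell$. Let $\ep=(\ep_1,\dots,\ep_d)$ be a sequence in $\{1,\dots,\ell\}$ in which $j$ occurs $d_j$ times. We assume that each $L_j^{\circ d_j}$ is simple. This is automatic if $\ep$ has no repetitions. Put
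\[
\tM(\ep)=\tL_{\ep_1}\circ\dots\circ\tL_{\ep_d},\qquad M(\ep)=\tM(\ep)/z\tM(\ep)=L_{\ep_1}\circ\dots\circ L_{\ep_d}.
\]
Write $\ep^s$ and $\ep^c$ for the weakly decreasing and weakly increasing rearrangements of $\ep$.

By Theorem \ref{lefschetz} for two factors, the modules attached to all rearrangements of $\ep$ become isomorphic on inverting $z$. Apply Lemma \ref{unique} to the simple modules $L_j^{\circ d_j}$. It shows that for each rearrangement $\ep'$, the normalised isomorphism
\[
R_{\ep',\ep}\colon\tM(\ep)[z^{-1}]\to\tM(\ep')[z^{-1}]
\]
is unique up to a scalar. Following \cite{FH}, the \emph{monoidal Jantzen filtration} is defined by letting $F_nM(\ep)$ be the image in $M(\ep)$ of
\begin{equation}\label{filtration}
\tM(\ep)\cap\sum_{k\in\Z}\Big(z^kR_{\ep,\ep^s}\tM(\ep^s)\cap z^{n-k}R_{\ep^c,\ep}^{-1}\tM(\ep^c)\Big).
\end{equation}
Fujita and Hernandez take $a_j=j$ and work over $\kk[[z]]$. By flatness the completion does not change the filtration.

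The passage from Theorem \ref{lefschetz} to the next result follows their treatment of adapted words.

\begin{theorem}\label{jantzen}
There is an integer $c$ such that $F_nM(\ep)=\Gamma_{n+c}M(\ep)$ for all $n$. In particular the layers of the monoidal Jantzen filtration are semisimple. The same holds if the two maps in \eqref{filtration} are multiplied by arbitrary powers of $z$.
\end{theorem}

\begin{proof}
Let $X=\tM(\ep)[z^{-1}]$, and consider its graded submodules
\[
S=R_{\ep,\ep^s}\tM(\ep^s),\qquad C=R_{\ep^c,\ep}^{-1}\tM(\ep^c).
\]
Apply Theorem \ref{lefschetz} to the simple modules $L_j^{\circ d_j}$ with $d_j>0$. We obtain an integer $c$ and, for each $b$, a homogeneous basis $\{e\}$ of $S_b$ such that $\{z^{c-\deg e}e\}$ is a basis of $C_b$. Here degrees are measured in $X$. Then
\[
z^kS_b\cap z^{n-k}C_b=\bigoplus_ez^{\max(k,\,n+c-\deg e-k)}\kk[z]\,e.
\]
The minimum of the exponent over $k\in\Z$ is $\lceil(n+c-\deg e)/2\rceil$. This is the least $m$ for which $z^me$ has degree at least $n+c$. So the sum in \eqref{filtration} is $\Gamma_{n+c}X$. Its intersection with $\tM(\ep)$ is $\Gamma_{n+c}\tM(\ep)$, whose image is $\Gamma_{n+c}M(\ep)$. The normalisation of the two maps was not used.
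\end{proof}

Now fix a reduced word $(i_1,\dots,i_\ell)$ for $w$, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. For the rest of this section, $L_j$ is the self-dual cuspidal $R(\beta_j)$-module. We need the following facts about these modules.

\begin{theorem}\cite{TW,KKOP1,VV}\label{cuspidal}
\begin{enumerate}
\item Each $t^{d(d-1)/2}L_j^{\circ d}$ is simple and self-dual.
\item The restriction of $M(\ep^s)$ to $R(d_\ell\beta_\ell)\otimes\dots\otimes R(d_1\beta_1)$ is $L_\ell^{\circ d_\ell}\boxtimes\dots\boxtimes L_1^{\circ d_1}$.
\item The module $M(\ep^s)$ has a simple head, which occurs once among its ungraded composition factors. The shift of this head by $\sum_jd_j(d_j-1)/2$ is self-dual.
\item These heads are the simple objects of $\cC_w$. They span a subalgebra $\cK_w$ of $\cK$, and the classes $[M(\ep^s)]$ form a basis of it. The algebra $\cK_w$ is the quantum coordinate ring of $N(w)$. The self-dual simple modules give its normalised dual canonical basis, and the $L_j$ give the dual root vectors.
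\end{enumerate}
\end{theorem}

We identify $K(\cC_w)[t^{\pm1/2}]$ with $\cK_w$ as a module, by giving each simple object its self-dual grading. Regarding the layers as ungraded modules, put
\[
[M(\ep)]_t=\sum_nt^n\,[F_nM(\ep)/F_{n+1}M(\ep)].
\]
Also define
\begin{align*}
s(\ep)&=\sum_j\frac{d_j(d_j-1)}2+\sum_{u<v,\ \ep_u<\ep_v}(\beta_{\ep_u},\beta_{\ep_v}),\\
\gamma(\ep,\ep')&=\frac12\sum_{u,v}\sgn(\ep_u-\ep'_v)\,(\beta_{\ep_u},\beta_{\ep'_v}).
\end{align*}

\begin{lemma}\label{shift}
We have $[M(\ep)]_t=t^{s(\ep)}[M(\ep)]$ in $\cK_w$.
\end{lemma}

\begin{proof}
We have to show that $c=-s(\ep)$ in Theorem \ref{jantzen}.

We first compute the degree of $R_{\ep^c,\ep^s}$. Let $e$ be the idempotent giving the restriction in Theorem \ref{cuspidal}(2). The subspace $eM(\ep^s)$ is simple and generates $M(\ep^s)$. So the reduction of $R_{\ep^c,\ep^s}$ modulo $z$ is injective on it. The space $eM(\ep^c)$ has the same dimension, since the deformed modules are isomorphic after inverting $z$. It therefore consists only of the term belonging to the shuffle that reverses the order of the blocks. Comparing graded dimensions gives
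\[
\deg R_{\ep^c,\ep^s}=-\sum_{j>k}d_jd_k(\beta_j,\beta_k).
\]
As a special case, $R_{L_j,L_k}$ has degree $-(\beta_j,\beta_k)$ for $j>k$.

We can pass from $\ep^s$ to $\ep$, and then on to $\ep^c$, by repeatedly replacing an adjacent pair $(j,k)$ having $j>k$ by $(k,j)$. In total this happens $d_jd_k$ times for each $j>k$. The composite of the corresponding R-matrices has the same degree as $R_{\ep^c,\ep^s}$, so it is a nonzero scalar multiple of it. Both halves of the composite are thus nonzero modulo $z$. So up to scalars they are $R_{\ep,\ep^s}$ and $R_{\ep^c,\ep}$. In particular
\[
\deg R_{\ep,\ep^s}=-\sum_{u<v,\ \ep_u<\ep_v}(\beta_{\ep_u},\beta_{\ep_v}).
\]

Let $b$ label the head of $M(\ep^s)$. In the notation of the previous proof, $S_b\subset\tM(\ep)_b\subset C_b$ are free of rank one. The head survives in every nonzero quotient of $M(\ep^s)$, so $R_{\ep^c,\ep^s}$ is nonzero modulo $z$ on this component. Hence the three lattices are equal, and $c$ is the degree of their generator. By Theorem \ref{cuspidal}(3), this degree is
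\[
-\sum_j\frac{d_j(d_j-1)}2+\deg R_{\ep,\ep^s}=-s(\ep).\qedhere
\]
\end{proof}

The operation $*$ of Fujita and Hernandez is the bilinear operation determined by
\begin{equation}\label{star}
[M(\ep)]_t*[M(\ep')]_t=t^{\gamma(\ep,\ep')}[M(\ep\ep')]_t
\end{equation}
for weakly decreasing $\ep$ and $\ep'$, where $\ep\ep'$ is the concatenation.

\begin{theorem}\label{main}
For every reduced word, $*$ is the multiplication of $\cK_w$. Thus it is associative, and $(K(\cC_w)[t^{\pm1/2}],*)$ is the quantum coordinate ring of $N(w)$, with the simple modules as its normalised dual canonical basis. Moreover \eqref{star} holds for all sequences $\ep$ and $\ep'$, and the bar involution sends $[M(\ep)]_t$ to the class attached to the reversed sequence.
\end{theorem}

\begin{proof}
Let $\ep$ and $\ep'$ be arbitrary, of weights $\mu$ and $\nu$. By Lemma \ref{shift},
\[
[M(\ep)]_t\cdot[M(\ep')]_t=t^{(\mu,\nu)/2+s(\ep)+s(\ep')-s(\ep\ep')}[M(\ep\ep')]_t.
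\]
The exponent is a sum over pairs consisting of an entry $j$ of $\ep$ and an entry $k$ of $\ep'$. Such a pair contributes $(\beta_j,\beta_k)/2$ if $j>k$, contributes $-(\beta_j,\beta_k)/2$ if $j<k$, and contributes $(\beta_j,\beta_j)/2-1=0$ if $j=k$. So the exponent is $\gamma(\ep,\ep')$.

The multiplication of $\cK_w$ therefore satisfies \eqref{star} for all sequences. It agrees with $*$ on a basis, hence everywhere. By induction on $d$,
\[
[M(\ep)]_t=t^{-\sum_{u<v}\gamma(\ep_u,\ep_v)}[L_{\ep_1}]\cdots[L_{\ep_d}].
\]
The last claim follows, because the bar involution is an anti-automorphism and $\gamma$ is skew-symmetric.
\end{proof}

\section{Quantum loop algebras}

Let $\g$ be a finite dimensional simple Lie algebra. We work in the Hernandez--Leclerc category of finite dimensional modules over its quantum loop algebra at generic $q$, with the conventions of \cite{FH}. The simple objects $L(m)$ are indexed by dominant monomials in variables $Y_{i,p}$, where $i$ is a vertex and $p$ is now an integer of prescribed parity. Write $m'\le m$ if $m/m'$ is a product of the root monomials $A_{i,p}$.

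The quantum Grothendieck ring $K_t$ of \cite{He} lies in a quantum torus. This torus has the Laurent monomials as a bar-invariant basis, with product $m\cdot m'=t^{\gamma(m,m')}mm'$. The ring $K_t$ has a basis of simple $(q,t)$-characters $L_t(m)$, and we identify $[L(m)]$ with $L_t(m)$ additively.

Fix distinct fundamental modules $V_j=L(y_j)$ for $1\le j\le\ell$, and integers $a_1<\dots<a_\ell$. Deform $V_j$ over power series in $z$ by multiplying its spectral parameter by $e^{a_jz}$. Define $\tM(\ep)$ and $M(\ep)$ using tensor products. Define $F_\bullet M(\ep)$ by \eqref{filtration}, using the isomorphisms that match the tensor products of highest weight vectors. When the $V_j$ are numbered so that the $M(\ep^s)$ are standard modules, this is the filtration of \cite{FH}. We allow any numbering.

Let $E_t(\ep)$ be the product $L_t(y_{\ep_1})\cdots L_t(y_{\ep_d})$, rescaled by a power of $t^{1/2}$ so that its highest monomial has coefficient one. When the factors are in standard order this is the standard basis element $M_t(m)$. Recall that $L_t(m)$ is characterised by bar invariance and
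\begin{equation}\label{KL}
L_t(m)\in M_t(m)+\sum_{m'<m}t\Z[t]\,M_t(m').
\end{equation}
If $\ep$ and $\ep'$ have highest monomials $m$ and $m'$, then $E_t(\ep)E_t(\ep')=t^{\gamma(m,m')}E_t(\ep\ep')$. This has the same form as the rule defining $*$. So \cite[Conjecture 1.3]{FH} follows once we know, for all $\ep$, that
\begin{equation}\label{goal}
[M(\ep)]_t=E_t(\ep).
\end{equation}

A Q-datum $\cQ$ for $\g$ determines a monoidal subcategory $\cC_\cQ$ \cite{FO}. The next theorem collects the known properties of quantum affine Schur--Weyl duality. Its use to transport Jantzen filtrations is explained in \cite[\S1.6]{FH}.

\begin{theorem}\cite{KKK,KKOP2,HL,FHOO}\label{SW}
Let $Q$ be a quiver on the unfolded Dynkin diagram of $\g$. There is an exact monoidal functor $\mathcal F$ from finite dimensional modules over the KLR algebras of $Q$ to $\cC_\cQ$, which ignores grading shifts and has the following properties.
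\begin{enumerate}
\item It induces a bijection from self-dual simple modules to simple objects of $\cC_\cQ$.
\item It extends to an exact functor on $z$-adic completions. This takes the deformation of $L$ with parameter $a$ to $\mathcal F(L)$ with its spectral parameter multiplied by $e^{az}$.
\item Sending $[L(b)]$ to $L_t(m)$, where $\mathcal F(L(b))\cong L(m)$, defines an algebra homomorphism $\cK\to K_t$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{core}
For $\g$ of any type, \eqref{goal} holds if all the $V_j$ lie in $\cC_\cQ$.
\end{corollary}

\begin{proof}
Write $V_j=\mathcal F(L_j)$. Tensor powers of $V_j$ are simple and $\mathcal F$ kills no simple module, so each $L_j^{\circ d}$ is simple. Thus Theorem \ref{jantzen} applies to the $L_j$.

For fixed $n$, formula \eqref{filtration} reduces to finitely many sums and intersections inside one lattice, so it commutes with $\mathcal F$. The images of the two R-matrices agree with the isomorphisms used in this section, up to units and powers of $z$. Hence $F_\bullet M(\ep)$ is a shift of the image of the grading filtration of $L_{\ep_1}\circ\dots\circ L_{\ep_d}$. By Theorem \ref{SW}(3), the two sides of \eqref{goal} agree up to a power of $t^{1/2}$.

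On the highest weight space, the three lattices in \eqref{filtration} coincide. So this space lies in layer zero, and the highest monomial has coefficient one on both sides.
\end{proof}

Now let $\g$ be of type $B_n$ or $C_n$, with $n\ge2$. Let $\g'$ be of type $B_N$ or $C_N$ respectively, with $N>n$. The diagram of $\g$ is a subdiagram $J$ of that of $\g'$. We write $L'$, $L'_t$, $M'$ and so on for the objects attached to $\g'$. For a monomial $m$, let $m_J$ be the result of setting $Y_{i,p}=1$ for $i\notin J$. Write $m'\le_Jm$ if $m/m'$ is a product of monomials $A_{j,p}$ with $j\in J$.

Fix a dominant monomial $m$ for $\g'$, of weight $\lambda$. If all weights of a module $M$ are at most $\lambda$, let $\theta_mM$ be the sum of its weight spaces with weights in $\lambda-\sum_{j\in J}\N\alpha_j$. This is a module over the quantum loop algebra of $\g$. The functor $\theta_m$ is exact and commutes with changes of spectral parameter. By \cite{CP}, the identity map is an isomorphism
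\begin{equation}\label{tensor}
\theta_{m_1}M_1\otimes\theta_{m_2}M_2\cong\theta_{m_1m_2}(M_1\otimes M_2),
\end{equation}
and for dominant $m'\le m$ we have
\begin{equation}\label{simple}
\theta_mL'(m')=\begin{cases}L(m'_J)&\text{if }m'\le_Jm,\\0&\text{otherwise.}\end{cases}
\end{equation}

There is a matching linear map $\theta_m$ on the span of the monomials $m'\le m$ in the quantum torus. It sends $m'$ to $m'_J$ if $m'\le_Jm$, and to zero otherwise. This is a form of the freezing operator of \cite{FQ}. The next lemma belongs to their method, and we include a proof.

\begin{lemma}\label{freeze}
The element $\theta_{m_1m_2}(x_1x_2)$ is a power of $t^{1/2}$ times $\theta_{m_1}(x_1)\theta_{m_2}(x_2)$. Formula \eqref{simple} holds with $L'_t$ and $L_t$ in place of $L'$ and $L$.
\end{lemma}

\begin{proof}
For $j\in J$, the monomial $A_{j,p}$ of $\g'$ restricts to that of $\g$. The number $\gamma(A_{j,p},m')$ depends only on the exponents of the $Y_{j,\bullet}$ in $m'$, through the same formula for both algebras. This gives the first claim.

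For the second it is enough to treat $m'=m$. We use the following facts from \cite{He,FM}. The ring $K_t$ is an intersection of subspaces $K_{j,t}$, one for each vertex. The space $K_{j,t}$ has a basis indexed by the $j$-dominant monomials $m''$. Each basis element is $m''$ times a polynomial in the $A_{j,\bullet}^{-1}$ with constant term one, and this polynomial depends only on the exponents of the $Y_{j,\bullet}$ in $m''$. An element of $K_t$ is determined by the coefficients of its dominant monomials. Finally, every monomial of $L_t(Y_{i,p})$ other than $Y_{i,p}$ is at most $Y_{i,p}A_{i,p+\mathsf d_i}^{-1}$, where $\mathsf d_i$ is the symmetriser, and no monomial satisfying this bound is dominant.

Suppose $m=Y_{i,p}$. If $i\notin J$, these facts give $\theta_mL'_t(m)=1$. If $i\in J$, they show that $\theta_mL'_t(m)$ lies in $K_{j,t}$ for all $j\in J$, and that its only dominant monomial is $Y_{i,p}$. In both cases it equals $L_t(m_J)$.

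Now let $m$ be arbitrary. By the first claim, $\theta_mM'_t(m')$ is $M_t(m'_J)$ if $m'\le_Jm$, and zero otherwise. Since $\theta_m$ commutes with the bar involution, \eqref{KL} gives $\theta_mL'_t(m)=L_t(m_J)$.
\end{proof}

\begin{theorem}\label{BC}
If $\g$ is of type B or C, then \eqref{goal} holds for all $\ep$. Hence $*$ is the multiplication of the quantum Grothendieck ring, and the filtered class of each standard module is $M_t(m)$.
\end{theorem}

\begin{proof}
We first choose $N$ and a Q-datum $\cQ$ for $\g'$ such that all $L'(y_j)$ lie in $\cC_\cQ$, as in \cite{FQ}. A Q-datum is given by a height function $\xi$ on the unfolded diagram, which has type $A_{2N-1}$ or $D_{N+1}$. By \cite{FO}, the fundamental modules are indexed by certain pairs $(\imath,p)$ with $\imath$ a vertex of this diagram. Those in $\cC_\cQ$ are the ones with
\[
\xi_{\imath^*}-2h^\vee<p\le\xi_\imath.
\]
Here $h^\vee$ is the dual Coxeter number of $\g'$, and $\imath\mapsto\imath^*$ is induced by the longest element. The vertices over $J$ form a connected set, stable under this involution, whose size is independent of $N$. The values of $\xi$ at adjacent vertices differ by at most three. So the values of $\xi$ over $J$ lie in an interval of bounded length, while $h^\vee$ tends to infinity with $N$. We may add any multiple of four to $\xi$. The required choice is therefore possible for large $N$.

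By Corollary \ref{core}, $[M'(\ep)]_t=E'_t(\ep)$. Let $m$ be the highest monomial. By \eqref{tensor}, $\theta_m$ takes the three deformed modules in \eqref{filtration} for $\g'$ to those for $\g$. It keeps the highest weight vectors, so it also matches the isomorphisms between them. Every term in \eqref{filtration} is the sum of its weight spaces, and hence
\[
\theta_mF_nM'(\ep)=F_nM(\ep).
\]
Now \eqref{simple} and Lemma \ref{freeze} give
\[
[M(\ep)]_t=\theta_m[M'(\ep)]_t=\theta_mE'_t(\ep)=E_t(\ep).\qedhere
\]
\end{proof}

\end{document}
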